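\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathcal C}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\eps}{\epsilon}

\title{Hyperscaling for critical oriented percolation\\ in dimensions $d\le 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For critical oriented percolation on $\Z^d\times\Z_+$, let $\rho$, $\eta$ and
$\nu$ be the exponents of the survival probability, the expected population
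and the radius of gyration. We prove that if these exponents exist in the
logarithmic sense, then either they obey the hyperscaling relation
$d\nu=\eta+2\rho$, or $d>4$ and they take their mean-field values. Thus
hyperscaling holds for all $d\le4$. This was previously known only for $d=1$.
The proof uses neither planarity nor a small parameter, and it applies to the
nearest-neighbour model. Its main ingredient is a tail bound for every
subadditive measure of the size of the cluster, which we prove by induction,
in all dimensions and with no assumption on exponents.
\end{abstract}

\section{Hyperscaling}
\label{sec-intro}

\subsection{The hyperscaling relation}

Given a finite set $\Nc\subset\Z^d$, consider the graph with vertices
$\Z^d\times\Z$ and with a directed bond from $(x,t)$ to $(x+e,t+1)$ for each
$e\in\Nc$. Bonds are independently occupied with probability $p$, and are
otherwise vacant. We write $u\to v$ if a directed path of occupied bonds,
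possibly of length zero, leads from $u$ to $v$. Let $o=(0,0)$, and let
$\xi_n=\{x:o\to(x,n)\}$. We fix $p=p_c$ throughout, where $p_c$ is the
threshold above which $\xi_n$ has positive probability never to be empty.

The two-point function is $\tau_n(x)=\PP(x\in\xi_n)$. The survival
probability, expected population and radius of gyration are
\begin{equation}
\theta_n=\PP(\xi_n\ne\emptyset),\qquad
\chi_n=\sum_x\tau_n(x),\qquad
R_n=\Big(\frac1{\chi_n}\sum_x|x|^2\tau_n(x)\Big)^{1/2}.
\end{equation}
These are predicted to behave like $n^{-\rho}$, $n^\eta$ and $n^\nu$.

There is a simple inequality between the three exponents, due to Sakai
\cite{Sak02}. If $o\to(x,n)$, then an occupied path leaves $o$ during the
first half of the time interval, and an occupied path enters $(x,n)$ during
the second half. With Chebyshev's inequality, this gives
\begin{equation}\label{e:sakai}
\frac{3\chi_n}{4(4R_n+1)^d}\le\|\tau_n\|_\infty\le\theta_{\lfloor n/2\rfloor}^2,
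\end{equation}
and hence $d\nu\ge\eta+2\rho$. The \emph{hyperscaling relation} \cite{GT79}
is the equality
\begin{equation}\label{e:hyp}
d\nu=\eta+2\rho .
\end{equation}
It says that a forward cluster and a backward cluster which both survive, and
which start within a distance $R_n$ of each other, have a substantial chance
to meet.

The relation cannot hold in all dimensions. Critical branching random walk has
the \emph{mean-field} exponents $(\rho,\eta,\nu)=(1,0,\frac12)$, which obey
\eqref{e:hyp} only when $d=4$, and the lace expansion shows that oriented
percolation has the same exponents in high dimensions. Our goal is to prove
that this is the only way in which \eqref{e:hyp} can fail.

\subsection{Assumptions}

The first assumption specifies the model, and is in force throughout.

\smallskip\noindent
{\bf Assumption N}. The finite set $\Nc$ contains a nonzero point, and is
invariant under permutations and sign changes of the coordinates.

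\smallskip\noindent
{\bf Example.} The nearest-neighbour model has $\Nc=\{x:\|x\|_1=1\}$. The
spread-out model has $\Nc=\{x:\|x\|_\infty\le L\}$, and any $L\ge1$ is allowed.

\smallskip
Under Assumption~N, $0<p_c<1$. Also, $\chi_{m+n}\le\chi_m\chi_n$, and $\chi_n$
is continuous in $p$. If some $\chi_n$ were less than $1$, the process would
therefore die out for some $p>p_c$. Consequently,
\begin{equation}\label{e:crit}
\chi_n\ge1,\qquad \theta_n\ge \mbox{const.}\,n^{-d}\qquad(n\ge1).
\end{equation}

The second assumption gives a meaning to \eqref{e:hyp}.

\smallskip\noindent
{\bf Assumption E}. There are $\rho,\eta,\nu\ge0$ such that, as $n\to\infty$,
\begin{equation}
\theta_n=n^{-\rho+o(1)},\qquad\chi_n=n^{\eta+o(1)},\qquad R_n=n^{\nu+o(1)} .
\end{equation}

\smallskip
Nothing is assumed about crossing probabilities, about higher moments of the
cluster, or about the dependence of $\tau_n(x)$ on $x$.

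\subsection{Main results}
\label{sec-results}

\begin{theorem}\label{thm-1}
Let $d\le4$, and suppose that Assumption~E holds. Then $d\nu=\eta+2\rho$.
\end{theorem}

Theorem~\ref{thm-1} follows from a dichotomy which is valid in every
dimension. For a vertex $u=(x,n)$, we write $\tau(u)=\tau_n(x)$, with
$\tau(u)=0$ if $n<0$.

\begin{theorem}\label{thm-2}
Let $d\ge1$, and suppose that Assumption~E holds. Then exactly one of the
following is true:\\
(a) $d\nu=\eta+2\rho$;\\
(b) $d>4$, $(\rho,\eta,\nu)=(1,0,\frac12)$, and the triangle diagram
$\sum_{u,v}\tau(u)\tau(v-u)\tau(v)$ is finite.\\
In both cases, $\|\tau_n\|_\infty=n^{\eta-d\nu+o(1)}$.
\end{theorem}

The next theorem is the basis of the proof, and does not require
Assumption~E. Let $\CC_n(u)$ be the set of vertices that can be reached from
$u$ by an occupied path of length at most $n$, and let $\CC_n=\CC_n(o)$. A
\emph{size function} is a translation invariant map $\Psi$ from finite sets of
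vertices to $[0,\infty)$, such that $\Psi(\emptyset)=0$ and
\begin{equation}
\Psi(S)\le\Psi(S\cup S')\le\Psi(S)+\Psi(S').
\end{equation}
Cardinality is an example. Another is the probability that $S$ meets a given
stationary random set.

\begin{theorem}\label{thm-3}
Let $d\ge1$. For all $\eps,k>0$ there is a constant $C$ such that, for every
size function $\Psi$ and every $n\ge1$,
\begin{equation}
\PP\Big(\Psi(\CC_n)>n^\eps\,\frac{\EE\Psi(\CC_{3n})}{\theta_n}\Big)\le Cn^{-k}.
\end{equation}
\end{theorem}

One consequence is the scaling relation for the size of the whole cluster
$\CC=\bigcup_n\CC_n$.

\begin{cor}\label{cor-vol}
Let $d\ge1$, and suppose that $\rho$ and $\eta$ exist. Then, as $s\to\infty$,
\begin{equation}
\PP(|\CC|\ge s)=s^{-\rho/(1+\eta+\rho)+o(1)}.
\end{equation}
\end{cor}

We do not prove that the exponents exist. Nor do we prove that (b) is the
alternative that occurs for every $\Nc$ when $d>4$, as is expected.

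\subsection{High and low dimensions}

In high dimensions, the critical behaviour is known from the lace expansion.
Nguyen and Yang \cite{NY93,NY95} proved the triangle condition and a Gaussian
limit for the two-point function, for large $d$ and for sufficiently
spread-out models with $d>4$. The inductive method of van der Hofstad and
Slade \cite{HS02,HS03} gives more detailed results for the spread-out models,
including a bound of order $n^{-d/2}$ on $\|\tau_n\|_\infty$. For the value
$\rho=1$, see \cite{HH13}. These results all need a small parameter. In
Theorem~\ref{thm-2}, its place is taken by the gap $d\nu-\eta-2\rho$, which
may have any positive value.

In low dimensions, \eqref{e:hyp} was proved for the nearest-neighbour model
with $d=1$ by Sakai \cite{Sak18}, assuming the existence of two of the three
exponents. His proof rests on the box-crossing property of Duminil-Copin,
Tassion and Teixeira \cite{DTT18}, and thus on planarity. The same is true of
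Kesten's scaling relations for unoriented planar percolation \cite{Kes87}. For
unoriented percolation in general dimensions, Borgs, Chayes, Kesten and
Spencer \cite{BCKS99} derived hyperscaling from a hypothesis on crossing
probabilities, and Hutchcroft \cite{Hut25} has proved it for long-range models
of low effective dimension. We know of no earlier proof of \eqref{e:hyp} for
a finite-range model with $d=2$ or $d=3$.

Several of our tools have precursors. Lemma~\ref{lem-dfs} is related to the
tree-graph inequalities of Aizenman and Newman \cite{AN84} and to Hutchcroft's
universal tightness theorem \cite{Hut21}. The latter compares a cluster with
the largest cluster in a box, whereas Theorem~\ref{thm-3} compares it with a
cluster that has merely survived. The averaged survival probability of
Section~\ref{sec-ih} appears in the work of Menshikov \cite{Men86}. The
fluctuation bound in Section~\ref{sec-rho} is of the kind used by Aizenman,
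Kesten and Newman \cite{AKN87}. The insertion of a short piece at one of many
places along a path is an idea from Kesten's work on self-avoiding walks
\cite{Kes63}. From percolation theory, the proofs use only the Harris--FKG
inequality and Russo's formula \cite{Gri99}.

\subsection{Organisation}

In Section~\ref{sec-ih}, we state the induction hypothesis for
Theorem~\ref{thm-3} and derive its consequences. The induction is advanced in
Section~\ref{sec-adv}. In Section~\ref{sec-glue}, the resulting bound on the
volume is used to join occupied paths with negligible loss in the exponents.
In Section~\ref{sec-spread}, we deduce that a convolution of two-point
functions cannot concentrate on much fewer than $R_n^d$ sites at each time.
Section~\ref{sec-pf} contains the proofs of the main results. There we suppose
that $d\nu>\eta+2\rho$, and show in turn that $\eta=0$, $\rho=1$ and
$\nu=\frac12$.

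We use the following conventions. The time coordinate of a vertex $u$ is
$t(u)$. The bonds from time $t$ to time $t+1$ form a \emph{layer}, and $\Fc_t$
is generated by the layers before time $t$. For a set $S$ of vertices,
$S_t=\{x:(x,t)\in S\}$ and $\tau(S)=\sum_{u\in S}\tau(u)$. The backward
cluster $\hat\CC_n(u)=\{v:u\in\CC_n(v)\}$ has the law of $\CC_n(u)$ with time
reversed. We write $\rad\CC_n$ for the maximum of $\|x\|_\infty$ over
$(x,t)\in\CC_n$. The constant $C$ may depend on $\Nc$ and on fixed exponents,
and may differ from one occurrence to the next.

A sequence is \emph{negligible} if it is $O(n^{-k})$ for every $k$. An event
holds \emph{with overwhelming probability} (w.o.p.) if its complement has
negligible probability. We write $f\lesssim g$ if, for each $\eps>0$, we have
$f\le n^\eps g$ for large $n$, uniformly in all other variables. For random
$f$, ``$f\lesssim g$ w.o.p.'' means that $f\le n^\eps g$ w.o.p.\ for each
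$\eps>0$.

\section{Induction hypothesis}
\label{sec-ih}

Assumption~E is not used until Section~\ref{sec-volrad}.

\subsection{Statement and initialisation}

Let
\begin{equation}
\Theta_n=\sum_{s=0}^{n-1}\theta_s,\qquad\bar\theta_n=\frac{\Theta_n}{n}.
\end{equation}
Then $\Theta_n$ is increasing, $\bar\theta_n$ is non-increasing, and
$\bar\theta_n\ge\theta_n$. The induction is on an exponent $a>0$, and the
hypothesis is the following.

\begin{description}
\item[(H$_a$)] The sequence
$\sup_\Psi\PP\big(\Psi(\CC_n)>n^a\bar\theta_n^{-1}\EE\Psi(\CC_{3n})\big)$
is negligible, where the supremum is over all size functions.
\end{description}

Since $\Psi(\CC_n)\le|\CC_n|\Psi(\{o\})\le Cn^{d+1}\EE\Psi(\CC_{3n})$, the
hypothesis holds for $a=d+2$.

\subsection{Discussion of the induction hypothesis}

If $\Psi(\CC_n)$ is unusually large, then the cluster contains a path along
which many short pieces have unusually valuable descendants. By Markov's
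inequality, such a piece is rare up to time $n$. A surviving cluster has many
opportunities to produce one, so it must be rarer still up to a much earlier
time $\ell$. The hypothesis at scale $\ell$ then prevents these pieces from
occurring many times in quick succession. For this last step, the hypothesis
is applied to a new size function, namely the probability of producing such a
piece. This is the reason for treating all size functions at once.

\subsection{Consequences of the induction hypothesis}

A \emph{pattern} is a family $\Ec$ of finite sets of vertices which is closed
under translations and under passing to larger sets. Given a pattern, we write
$q_n=\PP(\CC_n\in\Ec)$. The first lemma counts the opportunities mentioned
above, and does not need (H$_a$).

\begin{lemma}\label{lem-marks}
Let $n,\ell\ge1$.\\
(a) For every pattern,
\begin{equation}
q_{n+\ell}\ge\frac{\Theta_nq_\ell}{3\Theta_\ell+2nq_\ell}.
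\end{equation}
(b) Let $X,B$ be sets of vertices with $\tau(B)<\infty$, and let $M$ be the
expected number of times $s<n$ for which $\xi_s\cap X_s\ne\emptyset$. Then
\begin{equation}
\tau(X+B)\ge\frac{M^2}{2\Theta_n^2}\,\tau(B).
\end{equation}
\end{lemma}

\begin{proof}
(a) If $\xi_s\ne\emptyset$, let $u_s$ be the first vertex of
$\xi_s\times\{s\}$ in lexicographic order. Let $I_s$ be the event that $u_s$
is defined and $\CC_\ell(u_s)\in\Ec$, and let $Z$ count the $s<n$ for which
$I_s$ occurs. Then $\EE Z=\Theta_nq_\ell$, and $Z>0$ implies
$\CC_{n+\ell}\in\Ec$.

Let $s<s'$. Whether $I_s$ occurs is known at time $s'$, unless $s'-s<\ell$ and
the cluster of $u_s$ is still alive at time $s'$. Therefore
\[
\PP(I_s\cap I_{s'})\le
q_\ell\big(\PP(I_s)+\theta_s\theta_{s'-s}1\{s'-s<\ell\}\big).
\]
Hence $\EE Z^2\le(1+2nq_\ell+2\Theta_\ell)\EE Z$, and we apply
$\PP(Z>0)\ge(\EE Z)^2/\EE Z^2$.

(b) Now let $u_s$ be the first vertex of $(\xi_s\cap X_s)\times\{s\}$, if
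there is one. Let $Z_y$ count the $s<n$ for which $u_s\to y$ and $y-u_s\in B$.
Then $\sum_y\EE Z_y=M\tau(B)$. If $s\le s'$ both contribute to $Z_y$, then the
cluster of $u_s$ is alive at time $s'$. Conditioning on $\Fc_{s'}$ gives
\[
\sum_y\EE Z_y^2\le2\sum_{s\le s'<n}\theta_s\theta_{s'-s}\tau(B)
\le2\Theta_n^2\tau(B).
\]
Since $\sum_y\PP(Z_y>0)\le\tau(X+B)$, the Cauchy--Schwarz inequality completes
the proof.
\end{proof}

Let $\gamma$ be an occupied path from $o$, with vertex $\gamma_s$ at time $s$.
We say that $\gamma$ \emph{repeats $\Ec$ $k$ times by time $\ell$} if there
are times $0\le s_1<t_1\le s_2<\dots\le s_k<t_k\le\ell$, with $s_k$ at most
the length of $\gamma$, such that $\CC_{t_i-s_i}(\gamma_{s_i})\in\Ec$ for each
$i$.

\begin{lemma}\label{lem-rep}
Assume (H$_a$), and suppose that
\begin{equation}\label{e:rephyp}
q_{4\ell}\le\frac{\bar\theta_\ell}{\ell^{a}\log^2\ell}.
\end{equation}
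Then the probability that some occupied path from $o$ repeats $\Ec$ at least
$\log^2\ell$ times by time $\ell$ is at most a negligible function of $\ell$,
which does not depend on $\Ec$.
\end{lemma}

\begin{proof}
For finite $A\subset\Z^d$, let $\psi(A)$ be the probability that
$\CC_\ell(u)\in\Ec$ for some $u\in A\times\{0\}$. Then
$\Psi(S)=\max_t\psi(S_t)$ is a size function. For $t\le3\ell$, we have
$\psi(\xi_t)\le\PP(\CC_{4\ell}\in\Ec\mid\Fc_t)$. By Doob's inequality,
$\PP(\Psi(\CC_{3\ell})\ge v)\le q_{4\ell}/v$. Since also
$\Psi(\CC_{3\ell})\le C\ell^dq_{4\ell}$, integration over $v$ gives
$\EE\Psi(\CC_{3\ell})\le Cq_{4\ell}\log\ell$. By (H$_a$) and \eqref{e:rephyp},
the probability that $\Psi(\CC_\ell)>\frac12$ is at most a negligible function
$\delta_\ell$.

Let $T_0=0$, and let $T_{k+1}$ be the first time $t\ge T_k$ such that
$\CC_{t-T_k}(u)\in\Ec$ for some $u\in\xi_{T_k}\times\{T_k\}$. These are
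stopping times, and
$\PP(T_{k+1}\le\ell\mid\Fc_{T_k})\le\psi(\xi_{T_k})$ when $T_k\le\ell$. Thus
$\PP(T_{k+1}\le\ell)\le\frac12\PP(T_k\le\ell)+\delta_\ell$, and so
$\PP(T_k\le\ell)\le2^{-k}+2\delta_\ell$. Finally, if $\gamma$ repeats $\Ec$ as
in the definition, then $T_i\le t_i$ for each $i$. Indeed, if
$T_{i-1}\le s_i$, then the cluster of $\gamma_{T_{i-1}}$ contains that of
$\gamma_{s_i}$.
\end{proof}

\section{The induction advanced}
\label{sec-adv}

In Sections~\ref{sec-decomp}--\ref{sec-step}, we prove the following
proposition.

\begin{prop}\label{prop-adv}
If (H$_a$) holds, then (H$_{a'}$) holds for every $a'>a^*$, where
\begin{equation}
a^*=a-\frac{a^3}{2(1+a)^2}.
\end{equation}
Consequently, (H$_a$) holds for every $a>0$.
\end{prop}

The second statement follows from the first. In fact, $a^*$ is continuous in
$a$ and less than $a$, so the set of $a$ for which (H$_a$) holds cannot have a
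positive infimum.

\subsection{The decomposition}
\label{sec-decomp}

Fix a large $n$ and a size function $\Psi$ which is not identically zero. We
normalise so that $\EE\Psi(\CC_{3n})=1$. All estimates below are uniform in
$\Psi$. For finite $A\subset\Z^d$ and a finite set $S$ of vertices, let
\begin{equation}
\Psi'(A)=\EE\,\Psi\Big(\bigcup_{u\in A\times\{0\}}\CC_n(u)\Big),\qquad
\Phi(S)=\Psi(S)+\max_t\Psi'(S_t).
\end{equation}
Then $\Phi$ is a size function. For $t\le2n$, we have
$\Psi'(\xi_t)\le\EE[\Psi(\CC_{3n})\mid\Fc_t]$. The inequalities of Markov and
Doob, together with $\Phi(\CC_{2n})\le2|\CC_{2n}|$, therefore give
\begin{equation}\label{e:Phi}
\PP(\Phi(\CC_{2n})\ge v)\le\frac4v,\qquad\EE\Phi(\CC_{2n})\le C\log n.
\end{equation}

Let $\alpha=a/(2+2a)$ and $j=\lceil n^{1-\alpha}\rceil$. The \emph{blocks} of
an occupied path $\gamma$ from $o$, of length $t$, are the sets
$\CC_j(\gamma_{ij})$ with $0\le i\le t/j$. The \emph{top} of the $i$th block
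is its part at time $(i+1)j$, and its other vertices are called
\emph{interior}. The \emph{weight} of $\gamma$ is the sum of $\Phi$ over its
blocks.

\begin{lemma}\label{lem-dfs}
Let $W\ge1$, and let $\mathcal B$ be the event that some occupied path from
$o$, of length at most $n$, has weight greater than $W$. Then, for $k\ge1$,
\begin{equation}
\PP(\Psi(\CC_n)>3kW)\le2^{1-k}+2\PP(\mathcal B).
\end{equation}
\end{lemma}

\begin{proof}
We explore $\CC_n$ by depth-first search, and list its vertices
$w_1,w_2,\ldots$ in the order of discovery. Let $i_0=0$, and let $i_{k+1}$ be
the least $i$ such that $\Psi(\{w_{i_k+1},\dots,w_i\})>2W$, or $\infty$ if
there is no such $i$. If $i_k=\infty$, then $\Psi(\CC_n)\le k(2W+1)\le3kW$. It
therefore suffices to show that, for $k\ge1$,
\begin{equation}\label{e:dfs}
\PP(i_{k+1}<\infty)\le\tfrac12\PP(i_k<\infty)+\PP(\mathcal B).
\end{equation}

Stop the search when $w_{i_k}$ is discovered, and let $\gamma$ be the current
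search path from $o$ to $w_{i_k}$. Call a discovered vertex \emph{finished} if
it is not on $\gamma$. Since the graph has no directed cycles, all descendants
in $\CC_n$ of a finished vertex have been discovered. Next, reveal the blocks
of $\gamma$, by examining all bonds that start at their interior vertices. The
weight of $\gamma$ is now known. Every examined bond starts at a finished
vertex or at an interior vertex of a block. Let $\tilde\omega$ be the
configuration obtained by resampling the examined bonds. It has law $\PP$, and
is independent of what has been revealed.

Suppose that $w\in\CC_n$ is undiscovered by the search and lies in no block,
and take an occupied path from $o$ to $w$. This path contains no finished
vertex. Its last vertex in the union of the blocks is not interior to any
block, and so lies in a top. From that vertex on, the path uses no examined
bond. Thus $w$ is reached from the top of a block in $\tilde\omega$, within
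$n$ steps. By subadditivity, the conditional expectation of $\Psi$ of the
undiscovered part of $\CC_n$ is at most the weight of $\gamma$. If this weight
is at most $W$, then $i_{k+1}<\infty$ has conditional probability at most
$\frac12$, by Markov's inequality. This proves \eqref{e:dfs}.
\end{proof}

\subsection{The induction step}
\label{sec-step}

Assume (H$_a$), and fix a small $\eps>0$. We will show that w.o.p.\ every
occupied path from $o$ of length at most $n$ has weight at most
\begin{equation}\label{e:W}
W=n^{a^*+2\eps}\bar\theta_n^{-1}.
\end{equation}
Proposition~\ref{prop-adv} then follows from Lemma~\ref{lem-dfs}, with
$k=\lceil\log^2n\rceil$.

There are at most $Cn^{d+1}$ vertices that such a path can visit. We apply
(H$_a$) to $\Phi$, at scale $j$, at each of them. By \eqref{e:Phi} and
$\bar\theta_j\ge\bar\theta_n$, w.o.p.\ every block $S$ obeys
\begin{equation}
\Phi(S)\le n^{(1-\alpha)a+\eps}\bar\theta_n^{-1}.
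\end{equation}
The blocks with $\Phi(S)<16\bar\theta_n^{-1}$ contribute at most
$Cn^\alpha\bar\theta_n^{-1}$ to the weight, and $\alpha\le a/2\le a^*$.

To treat the other blocks, let $h$ be a power of $2$ with
$16\le h\le n^{(1-\alpha)a+\eps}$. Define
\[
\Ec=\{S:\Phi(S)\ge h\bar\theta_n^{-1}\},\qquad
\ell=\big\lfloor(hn^{1-\eps})^{1/(1+a)}\big\rfloor .
\]
Then $\ell$ is at least a fixed positive power of $n$, and
$\ell\le n^{1-\alpha a/(1+a)}$. In particular, $4\ell\le n$ and
$\ell^a\le n^{a^*}$. By \eqref{e:Phi},
$q_{2n}\le4\bar\theta_n/h\le\bar\theta_n/4$. Lemma~\ref{lem-marks}(a)
therefore gives
\[
\Theta_nq_{4\ell}\le q_{2n}(3\Theta_{4\ell}+2nq_{4\ell})
\le3\Theta_{4\ell}q_{2n}+\tfrac12\Theta_nq_{4\ell}.
\]
Since $\Theta_{4\ell}\le4\ell\bar\theta_\ell$, it follows that
\begin{equation}
q_{4\ell}\le\frac{96\,\ell\,\bar\theta_\ell}{hn}
\le96\,n^{-\eps}\ell^{-a}\bar\theta_\ell .
\end{equation}
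Thus \eqref{e:rephyp} holds.

If $\ell\ge j$, we divide the blocks of a path into at most $Cn/\ell$ groups
of at most $\lfloor\ell/j\rfloor$ consecutive blocks. By Lemma~\ref{lem-rep},
applied at every possible starting vertex, w.o.p.\ no group of any path has
more than $\log^2n$ blocks in $\Ec$. If $\ell<j$, then a path has at most
$Cn/\ell$ blocks in all. In either case, w.o.p.\ the blocks with
$h\le\bar\theta_n\Phi(S)<2h$ contribute at most
\[
C\,\frac{hn}{\ell}\,\bar\theta_n^{-1}\log^2n
\le Cn^\eps\ell^a\bar\theta_n^{-1}\log^2n
\le Cn^{a^*+\eps}\bar\theta_n^{-1}\log^2n
\]
to the weight of any path. Summation over the $O(\log n)$ values of $h$ gives
\eqref{e:W}, and the induction is advanced. \qed

\subsection{Bounds on the volume and the radius}
\label{sec-volrad}

Lemma~\ref{lem-rep} is now available for every $a>0$.

\begin{lemma}\label{lem-typ}
(a) $\theta_n\gtrsim\bar\theta_n$.\\
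(b) Let $0<\eps<s$ and $k>0$. If $n$ is sufficiently large and
$\PP(\rad\CC_n\ge n^s)\ge n^{-k}$, then
$\PP(\rad\CC_{4n}\ge n^{s-\eps})\ge n^{-\eps}\theta_n$.
\end{lemma}

\begin{proof}
(a) Let $\Ec$ consist of the sets containing two vertices whose times differ
by at least $n$, and let $\ell=n\lceil\log^3n\rceil$. Then
$q_{4\ell}=\theta_n$. A path of length $\ell$ repeats $\Ec$ more than
$\log^2\ell$ times, and such a path exists with probability at least
$\mbox{const.}\,\ell^{-d}$, by \eqref{e:crit}. Hence, for each $a>0$,
\eqref{e:rephyp} fails for large $n$. This gives
$\theta_n\gtrsim\bar\theta_\ell\gtrsim\bar\theta_n$.

(b) Let $\Ec$ consist of the sets containing two vertices whose spatial
positions differ by at least $2n^{s-\eps}$ in the supremum norm. A path with
displacement at least $n^s$ repeats $\Ec$ more than $\log^2n$ times. Hence
\eqref{e:rephyp} fails for $\ell=n$ and $a=\eps/2$.
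\end{proof}

From now on, Assumption~E is in force. By Lemma~\ref{lem-typ}(a) and
$\Theta_n\ge1$, we have $\rho\le1$ and $\Theta_n=n^{1-\rho+o(1)}$. Let
\begin{equation}
\Lambda_n=\EE|\CC_n|=\sum_{t=0}^n\chi_t=n^{1+\eta+o(1)}.
\end{equation}
We apply Proposition~\ref{prop-adv} with $\Psi(S)=|S|$, and use the bound
$|\CC_r|\le Cr^{d+1}$ when $r$ is less than a small power of $n$. This shows
that w.o.p., simultaneously for all $1\le r\le9n$ and all vertices $w$ within
distance $Cn$ of $o$,
\begin{equation}\label{e:vol}
|\CC_r(w)|+|\hat\CC_r(w)|\lesssim r^{1+\eta+\rho}.
\end{equation}
The exponent $\nu$ plays no role in \eqref{e:vol}. The next lemma shows that
it governs the largest displacement as well as the typical one.

\begin{lemma}\label{lem-rad}
Suppose that $\nu>0$.\\
(a) For each $\eps>0$ and all large $n$,
$\PP(\rad\CC_{4n}\ge n^{\nu-\eps})\ge n^{-\rho-\eps}$.\\
(b) $\rad\CC_n\lesssim n^\nu$ w.o.p.
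\end{lemma}

\begin{proof}
By \eqref{e:crit}, $R_n^2\le dn^{2s}+Cn^{d+2}\PP(\rad\CC_n\ge n^s)$. For
$0<s<\nu$, the last probability is therefore at least $n^{-d-2}$ for large
$n$. Thus (a) follows from Lemma~\ref{lem-typ}(b).

Let $\zeta$ be the infimum of those $s$ for which $\rad\CC_n\le n^s$ w.o.p.
Then $\nu\le\zeta\le1$, and we must show that $\zeta\le\nu$. Fix a small
$\eps>0$, and let $r=\frac12n^{\zeta-2\eps}$. By Lemma~\ref{lem-typ}(b) and
symmetry, there are infinitely many $n$ for which, with probability at least
$n^{-\rho-2\eps}$, an occupied path from $o$ reaches $\{x_1\ge2r\}$ by time
$4n$. By definition of $\zeta$, w.o.p.\ every such path has at least
$\lfloor r^{1/(\zeta+\eps)}\rfloor=n^{1-O(\eps)}$ vertices in $\{x_1\ge r\}$.
We apply Lemma~\ref{lem-marks}(b), with $5n$ in place of $n$, to
\[
X=\{(x,t):x_1\ge r,\ t\le4n\},\qquad B=\{(x,t):x_1\ge0,\ t\le n\}.
\]
Here $M\ge n^{1-\rho-O(\eps)}$ and $\tau(B)\ge\frac12\Lambda_n$. Therefore
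\[
n^{1+\eta+2\nu+o(1)}=\sum_{t\le5n}\chi_tR_t^2\ge r^2\tau(X+B)
\ge n^{1+\eta+2\zeta-O(\eps)} ,
\]
and hence $\zeta\le\nu$.
\end{proof}

\section{Gluing and insertion}
\label{sec-glue}

Let $\mu_n$ be the probability measure on vertices given by
\begin{equation}
\mu_n(u)=\Lambda_n^{-1}\tau(u)1\{t(u)\le n\}.
\end{equation}
Convolutions of $\mu_n$ are taken in space and time. We set $\eta'=\eta$ if
$\eta>0$, and $\eta'=1$ if $\eta=0$. In this section, we prove the following
lower bounds on the two-point function.

\begin{prop}\label{prop-glue}
Let $Y$ be a set of vertices.\\
(a) $\tau(Y)\gtrsim n^{1+\eta}\,[(\mu_n*\mu_n)(Y)]^2$.\\
(b) Let $1\le m\le n$, and let $G$ be a set of vertices with times in $[0,m]$
such that
\begin{equation}\label{e:adm}
\tau(G)\ge m^{1+\eta}(m/n)^{\eta'}.
\end{equation}
Then $\tau(Y+G)\gtrsim n^{1+\eta}\,[(\mu_n*\mu_n)(Y)]^2$.
\end{prop}

The point of (b) is that the lower bound does not involve $\tau(G)$. A
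displacement which is unlikely for a short path can be inserted into a long
path at no cost in the exponent.

\subsection{The spine}
\label{sec-spine}

Let $k\le3$, and let $\Yc$ be a set of $k$-tuples of vertices with
$0\le t(y_1)\le\dots\le t(y_k)\le3n$. Take the product of counting measure on
$\Yc$ with $\PP$, restrict it to the event $\{o\to y_1\to\dots\to y_k\}$, and
normalise. We call the resulting probability measure $\QQ$. In all our
applications, the normalising constant is at least $1$ for large $n$. Since
only polynomially many tuples contribute, an event that holds w.o.p.\ under
$\PP$ also holds w.o.p.\ under $\QQ$.

Under $\QQ$, we join each of $o,y_1,\dots,y_{k-1}$ to its successor by the
lexicographically first occupied path. The concatenation $\gamma$ of these
paths is the \emph{spine}. Given that the bonds of a path are occupied, the
event that it is the spine is decreasing in the other bonds. The Harris--FKG
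inequality therefore gives the following domination property.

\begin{description}
\item[(D)] Condition on the tuple, on the spine, and on all bonds outside a
given set of layers. Then an increasing event which depends only on non-spine
bonds in these layers has conditional probability at most its
$\PP$-probability.
\end{description}

\subsection{Counting bounds}

Write $y=y_k$. The \emph{backbone} is the set of $w$ with $o\to w\to y$. Let
$G$ be a set of vertices with times in $[0,m]$, where $1\le m\le n$. A
\emph{$G$-pair} is a pair $(u',v')$ with $v'-u'\in G$ and
$o\to u'\to v'\to y$. It is \emph{attached} if some occupied path from $u'$ to
$v'$ contains a vertex of the spine, and is otherwise \emph{detached}.

\begin{lemma}\label{lem-count}
Under $\QQ$, the following hold.\\
(i) The expected number of backbone vertices is $\lesssim n^{1+\eta}$.\\
(ii) The expected number of detached $G$-pairs is
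$\lesssim n^{1+\eta}\tau(G)$. It is also
$\lesssim n^{2+2\eta+2\rho}\max_{g\in G}\tau(g)$.\\
(iii) Let $J$ be an interval of at least $m$ times, which may depend on the
tuple. The expected number of attached $G$-pairs with $t(u')\in J$ is
$\lesssim|J|\,m^{1+2\eta}$.
\end{lemma}

\begin{proof}
We consider only vertices with times in $[0,t(y)]$. Call $w$ \emph{$r$-near}
if an occupied path of length at most $2r$ leads from $w$ to the spine, or
from the spine to $w$. For $r\ge1$, such a vertex lies in
$\hat\CC_{3r}(\gamma_s)$ or in $\CC_{3r}(\gamma_s)$, where $s$ is a multiple
of $r$ or $s=t(y)$. By \eqref{e:vol}, w.o.p.\ we therefore have, for all
$0\le r\le3n$ and all intervals $J$ with $|J|\ge r$,
\begin{equation}\label{e:near}
\#\{w:t(w)\in J,\ w\text{ is $r$-near}\}\lesssim|J|\,(r+1)^\eta\,\theta_r^{-1}.
\end{equation}
An \emph{$r$-arm} at $w$ is an occupied path of length $r$ which starts or
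ends at $w$ and uses no bond of the spine. An $r$-arm in a specified time
direction exists with $\PP$-probability at most $\theta_r$.

For a backbone vertex $w$, let $\pi^-(w)$ be a shortest occupied path from the
spine to $w$, and let $\pi^+(w)$ be a shortest occupied path from $w$ to the
spine. These paths use no bond of the spine. The \emph{scale} of two paths is
the largest $r\in\{0,1,2,4,8,\ldots\}$ which exceeds neither of their lengths.
There are $O(\log n)$ possible scales.

(i) Let $r$ be the scale of $\pi^-(w)$ and $\pi^+(w)$. The shorter path shows
that $w$ is $r$-near. The longer one contains an $r$-arm at $w$, in layers
that the shorter path does not use. Fix $w$, $r$ and the direction of the arm,
and apply (D) to the layers of the arm. The resulting contribution is at most
$\theta_r\QQ(w\text{ is $r$-near})$. Summation using \eqref{e:near} gives (i).

(ii) Let $r$ be the scale of $\pi^-(u')$ and $\pi^+(v')$. Suppose that
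$\pi^+(v')$ is the shorter; the other case is symmetric. Then $v'$ is
$r$-near, by virtue of bonds after time $t(v')$. Before time $t(v')$, there is
an $r$-arm ending at $u'$, followed by a path from $u'$ to $v'$ which avoids
the spine. By (D), the contribution is at most
$\theta_r\tau(v'-u')\QQ(v'\text{ is $r$-near})$. Summation gives the first
bound. For the second, we apply (D) to the layers between $t(u')$ and $t(v')$.
This gives the upper bound
$\max_{g\in G}\tau(g)\,\EE_\QQ[|\CC_{3n}|\,|\hat\CC_{3n}(y)|]$, and we use
\eqref{e:vol}.

(iii) For an attached pair, the lengths of $\pi^+(u')$ and $\pi^-(v')$ add up
to at most $t(v')-t(u')\le m$. Hence the four paths $\pi^\pm(u')$,
$\pi^\pm(v')$ use pairwise disjoint sets of layers. Let $r$ be the scale of
$\pi^\pm(u')$ and $r'$ that of $\pi^\pm(v')$, so that $r,r'\le m$. As in (i),
there are an $r$-arm at $u'$ and an $r'$-arm at $v'$, in disjoint sets of
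layers, and bonds in the remaining layers show that $u'$ is $r$-near and $v'$
is $r'$-near. By (D), the contribution for fixed $u',v',r,r'$ and fixed
directions of the arms is at most
\[
\theta_r\theta_{r'}\,\QQ(u'\text{ is $r$-near},\ v'\text{ is $r'$-near}).
\]
We sum over $t(u')\in J$ and $0\le t(v')-t(u')\le m$, and use \eqref{e:near}
twice.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-glue}}
\label{sec-gluepf}

(a) Let $\Yc$ consist of the pairs $(u,y)$ with $t(u)$ and $t(y)-t(u)$ in
$[0,n]$. The normalising constant is $\Lambda_n^2$, and $y$ has law
$\mu_n*\mu_n$ under $\QQ$. Let $Z_y$ be the number of $u$ with $(u,y)\in\Yc$
and $o\to u\to y$. By Lemma~\ref{lem-count}(i),
\[
\sum_{y\in Y}\EE Z_y=\Lambda_n^2\,(\mu_n*\mu_n)(Y),\qquad
\sum_y\EE Z_y^2\lesssim\Lambda_n^2\,n^{1+\eta}.
\]
Since $\PP(Z_y>0)\le\tau(y)$, the Cauchy--Schwarz inequality gives (a).

(b) Let $\Yc$ consist of the triples $(u,v,y)$ with $v-u\in G$, and with
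$t(u)$ and $t(y)-t(v)$ in $[0,n]$. The normalising constant is
$\Lambda_n^2\tau(G)$. Under $\QQ$, let $Z$ be the number of $G$-pairs
$(u',v')$ with $t(u')\le t(u)$. We argue as in (a), and order the two pairs in
the second moment by their starting times. For every set $X$, this gives
\begin{equation}\label{e:CS}
\tau(X)\ge\frac{\Lambda_n^2\,\tau(G)}{2\,\EE_\QQ Z}\,[\QQ(y\in X)]^2 .
\end{equation}
Since $u+(y-v)$ has law $\mu_n*\mu_n$, we have
$\QQ(y\in Y+G)\ge(\mu_n*\mu_n)(Y)$. It therefore suffices to prove that
$\EE_\QQ Z\lesssim n^{1+\eta}\tau(G)$.

The detached pairs obey this bound by Lemma~\ref{lem-count}(ii). If $\eta>0$,
then so do the attached pairs, by Lemma~\ref{lem-count}(iii), since
\eqref{e:adm} says that $nm^{1+2\eta}\le n^{1+\eta}\tau(G)$.

Suppose that $\eta=0$. The attached pairs with $t(u)-3m<t(u')\le t(u)$
contribute $\lesssim m^2\le n\tau(G)$. For an attached pair with
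$t(u')\le t(u)-3m$, we have $u'\to u$, and an occupied path of length $m$
starts at $v'$. These events depend only on layers before time $t(u)$, so the
sums over $v$ and $y$ cancel against the normalising constant. Let $E_g$ be
the event that $o\to g$ and that an occupied path of length $m$ starts at $g$.
Then $E_g\in\Fc_{2m}$ and $\PP(E_g)=\tau(g)\theta_m$. We translate $u'$ to
$o$, and use the fact that the sum of $\tau(u')$ is at most $\Lambda_n$. This
bounds the remaining contribution by
\begin{equation}\label{e:far}
\sum_{g\in G}\EE\big[|\CC_n\setminus\CC_{3m-1}|\,;E_g\big].
\end{equation}
For each $s\in(2m,3m]$, the conditional expectation of
$|\CC_n\setminus\CC_{3m-1}|$ given $\Fc_s$ is at most $|\xi_s|\Lambda_n$.
Averaging over $s$ and using \eqref{e:vol}, we find that \eqref{e:far} is at
most
\[
\frac{\Lambda_n}{m}\sum_{g\in G}\EE\big[|\CC_{3m}|\,;E_g\big]
\lesssim\frac nm\,m^{1+\rho}\,\theta_m\tau(G)\lesssim n\tau(G).
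\]
The negligible error from \eqref{e:vol} has been absorbed, using
$\tau(G)\ge1/n$. \qed

\section{The spread of the two-point function}
\label{sec-spread}

A large radius of gyration does not by itself prevent $\tau$ from
concentrating on a sparse set. In this section we exclude this, in the
following form.

\begin{prop}\label{prop-spread}
Suppose that $\nu>0$. For each $c>0$ there is a $c'>0$ such that, for large
$n$, every set $Y$ of at most $n^{1+d\nu-c}$ vertices obeys
$(\mu_n*\mu_n)(Y)\le n^{-c'}$.
\end{prop}

A small set must have gaps on some scale. We will use
Proposition~\ref{prop-glue}(b) to move its mass into these gaps.

\subsection{Prescribed displacements}

For $j\ge1$, let $B_j=[-j^\nu,j^\nu]^d\times[-j,j]$. When $\tau$ is applied to
a subset of $\R^{d+1}$, it is summed over the vertices in that subset.

\begin{lemma}\label{lem-cells}
Suppose that $\nu>0$. There is a constant $b$, depending only on
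$d,\rho,\eta,\nu$, with the following property. Fix $\beta>0$, let $n$ be
large, and set $K=\lceil n^\beta\rceil$. Let $j\ge K^2$, $\ell=K^2j$ and
$m=10d\ell$, and suppose that $m\le n$. Then, for every $g\in B_{Kj}$, the box
\begin{equation}
G_g=(0,9d\ell)+g+(6d+6)B_j
\end{equation}
has its times in $[0,m]$ and obeys $\tau(G_g)\ge K^{-b}m^{1+\eta}$.
\end{lemma}

\begin{proof}
Any factor $n^{o(1)}$ is at most $K$ for large $n$, so the constants in the
factors $K^{O(1)}$ below do not depend on $\beta$. Call $z\in\R^{d+1}$
\emph{good} if $\tau(z+3B_j)\ge K^{-O(1)}m^{1+\eta}$. This property is
preserved by permutations and sign changes of the spatial coordinates. By
Lemma~\ref{lem-rad}(b), w.o.p.\ we have $\rad\CC_m\le Km^\nu$, and
$\CC_{\lfloor j/K\rfloor}(w)\subset w+B_j$ for all $w\in\CC_m$. In particular,
$\tau(B_j)\ge K^{-O(1)}m^{1+\eta}$.

First, for every $t\in[0,5d\ell]$, there is a good point with time $t$.
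Indeed, the sum of $\chi_s$ over $s\in[t,t+j]$ is at least $j^{1+\eta}/K$, and
all but a negligible part of it is carried by $K^{O(1)}$ boxes $z+B_j$ with
$t(z)=t$.

Second, for every $h\in[0,(Kj)^\nu]$, there is a good point with first
coordinate $h$ and with time in $[0,4\ell]$. To see this, note that by
Lemma~\ref{lem-rad}(a) and symmetry, with probability at least
$K^{-O(1)}j^{-\rho}$ an occupied path from $o$ reaches $\{x_1\ge2(Kj)^\nu\}$
by time $4\ell$. Let $w$ be its first vertex in $\{x_1\ge h\}$. Outside a
negligible event, the path continues for at least $\lfloor j/K\rfloor$ steps
within $w+B_j$, and $w$ lies in one of $K^{O(1)}$ fixed boxes $z+B_j$ with
$z_1=h$ and $0\le t(z)\le4\ell$. For one of these $z$, the expected number of
times at which the cluster meets $z+2B_j$ is therefore at least
$K^{-O(1)}j^{1-\rho}\ge K^{-O(1)}\Theta_m$. By Lemma~\ref{lem-marks}(b), with
$m$ in place of $n$ and with $B=B_j$, this $z$ is good.

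Now write $(0,9d\ell)+g=(x,T)$, so that $8d\ell\le T\le10d\ell$. For each $i$,
take a good point with $i$th coordinate $x_i/2$ and with time $t_i\le4\ell$.
Take also the good point obtained from it by changing the signs of the other
spatial coordinates. These $2d$ points add up to $(x,2\sum_it_i)$. Finally,
take two good points $(x',t)$ and $(-x',t)$ with $2t=T-2\sum_it_i$. We have
thus written $(x,T)$ as a sum of $2d+2$ good points.

For sets $X_1,X_2$ with times at most $m$, Proposition~\ref{prop-glue}(a) at
scale $m$ gives
\[
\tau(X_1+X_2)\ge K^{-1}m^{1+\eta}\,[\mu_m(X_1)\mu_m(X_2)]^2 .
\]
We apply this $2d+1$ times to the boxes $z+3B_j$ around our good points. All
partial sums have times at most $9d\ell+Kj+(6d+6)j\le m$, and the lemma
follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-spread}}

We may assume that $c<1$ and that the times in $Y$ lie in $[0,2n]$. Let
$\sigma=c/(5+5d\nu)$. Choose $\beta\in(0,\sigma/4)$ with
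$b\beta<\sigma\eta'/2$, and let $K=\lceil n^\beta\rceil$. Let $k$ be the
largest integer with $K^k\le n^{1-\sigma}$, so that $k\le1/\beta$.

For $2\le i\le k$, we tile $\Z^{d+1}$ by products of dyadic intervals, called
\emph{$i$-cells}. Their spatial side is the largest power of $2$ not exceeding
$K^{i\nu}$, and their temporal side is the largest power of $2$ not exceeding
$K^i$. These tilings are nested. For $w\in Y$, let $\delta_i(w)$ be the
density of $Y$ in the $i$-cell containing $w$. By the choice of $\sigma$ and
$\beta$,
\[
\delta_2(w)\ge n^{-c/4},\qquad\delta_k(w)\le n^{-c/2}.
\]
Hence there is an $i\in[2,k)$ with
$\delta_{i+1}(w)\le n^{-c\beta/4}\delta_i(w)$. We divide $Y$ into $O(\log n)$
classes, according to the least such $i$ and to the integer part of
$\log_2\delta_i(w)$.

Let $Y'$ be one class, and let $j=K^i$ for its value of $i$. In every
$(i+1)$-cell, the proportion of $i$-cells that meet $Y'$ is at most
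$2n^{-c\beta/4}$. It follows that $Y'+(6d+6)B_j$ has density at most
$Cn^{-c\beta/4}$ in every translate of $B_{Kj}$. Thus, if $g$ is uniformly
distributed on the vertices of $B_{Kj}$, any given vertex belongs to $Y'+G_g$
with probability at most $Cn^{-c\beta/4}$. Since the times in $Y'+G_g$ are at
most $3n$, there is a $g$ for which
\begin{equation}
\tau(Y'+G_g)\le Cn^{-c\beta/4}\Lambda_{3n}.
\end{equation}
On the other hand, $m=10dK^2j\le n^{1-\sigma/2}$, and so
$K^{-b}\ge(m/n)^{\eta'}$. By Lemma~\ref{lem-cells}, $G_g$ obeys \eqref{e:adm}.
Proposition~\ref{prop-glue}(b) then gives
$[(\mu_n*\mu_n)(Y')]^2\lesssim n^{-c\beta/4}$. Summation over the classes
proves the proposition, with $c'=c\beta/9$. \qed

\section{Proof of the main results}
\label{sec-pf}

In Sections~\ref{sec-eta}--\ref{sec-nu}, we suppose that hyperscaling fails.
By \eqref{e:sakai}, this means that
\begin{equation}\label{e:gap}
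\kappa=\tfrac13(d\nu-\eta-2\rho)>0.
\end{equation}
In particular, $\nu>0$.

\subsection{The exponent $\eta$}
\label{sec-eta}

\begin{lemma}\label{lem-eta}
If \eqref{e:gap} holds, then $\eta=0$ and
$\|\tau_n\|_\infty\lesssim n^{-d\nu}$.
\end{lemma}

\begin{proof}
Let $m$ be large and even, and let $n=\lceil m^{1+\alpha}\rceil$, where
$\alpha>0$ obeys $\alpha(1+2\eta+2\rho)<\kappa$. Define
\[
G=\{g:0\le t(g)\le m,\ \tau(g)\le m^{-2\rho-\kappa}\}.
\]
At most $\Lambda_mm^{2\rho+\kappa}=m^{1+d\nu-2\kappa+o(1)}$ vertices with
times in $[0,m]$ lie outside $G$. By Proposition~\ref{prop-spread},
$(\mu_{m/2}*\mu_{m/2})(G)\ge\frac12$. By Proposition~\ref{prop-glue}(a),
$\tau(G)\gtrsim m^{1+\eta}$.

We now use \eqref{e:CS}, with $X$ the set of all vertices with times at most
$3n$. By Lemma~\ref{lem-count}(iii), the second bound of
Lemma~\ref{lem-count}(ii), and the choice of $\alpha$,
\[
\EE_\QQ Z\lesssim nm^{1+2\eta}+n^{2+2\eta+2\rho}m^{-2\rho-\kappa}
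\lesssim nm^{1+2\eta}.
\]
Therefore
\begin{equation}
\Lambda_{3n}\gtrsim\frac{n^{2+2\eta}m^{1+\eta}}{nm^{1+2\eta}}
=n^{1+\eta}(n/m)^\eta .
\end{equation}
Since $\Lambda_{3n}=n^{1+\eta+o(1)}$, this forces $\eta=0$.

For the second statement, fix $c>0$. We apply Proposition~\ref{prop-spread} to
the set on which $\mu_n*\mu_n$ exceeds $n^{-1-d\nu+c}$. This gives
$\mu_n*\mu_n=f+h$, with $f,h\ge0$, $\|f\|_\infty\le n^{-1-d\nu+c}$ and
$\|h\|_1\le n^{-c'}$. For a sufficiently large fixed $k$, it follows that
\[
\|\mu_n^{*2k}\|_\infty\le k\|f\|_\infty+\|h\|_1^k\le Cn^{-1-d\nu+c}.
\]
Whenever $t_1+\dots+t_{2k}=n$, we have
$\tau_n\le\tau_{t_1}*\dots*\tau_{t_{2k}}$. Averaging over all such
$t_1,\dots,t_{2k}\ge0$, and using $\eta=0$, gives
\[
\tau_n(x)\le Cn^{1-2k}\Lambda_n^{2k}\mu_n^{*2k}(x,n)\lesssim n^{-d\nu+c}.
\]
Since $c$ is arbitrary, the proof is complete.
\end{proof}

By Lemma~\ref{lem-eta} and \eqref{e:gap},
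\begin{equation}\label{e:sup}
\|\tau_n\|_\infty\le Cn^{-2\rho-\kappa}\qquad(n\ge1).
\end{equation}

\subsection{The exponent $\rho$}
\label{sec-rho}

\begin{lemma}\label{lem-rho}
If \eqref{e:gap} holds, then $\rho=1$.
\end{lemma}

\begin{proof}
We will show that there are many pivotal bonds, and that this requires a large
volume. Let $\QQ$ be the measure on pairs $(u,y)$ used for
Proposition~\ref{prop-glue}(a), and let $s=t(u)$. A \emph{bypass} is an
occupied path from $\gamma_{s_1}$ to $\gamma_{s_2}$, with $s_1\le s<s_2$,
which uses no bond of the spine.

\smallskip\noindent{\em Long bypasses.} We claim that, uniformly in $n$,
\begin{equation}\label{e:bypass}
\QQ(\text{there is a bypass with length in }[4m,8m))\le Cm^{-\kappa/2}.
\end{equation}
Let $w_-$ and $w_+$ be the vertices of the spine at times $(s-8m)\vee0$ and
$(s+8m)\wedge t(y)$. Let $V_-$ be the forward cluster of $w_-$, and $V_+$ the
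backward cluster of $w_+$, both restricted to the interval between these two
times. For fixed $w_-$ and $w_+$, the event that
$|V_-|\vee|V_+|>m^{1+\rho+\kappa/4}$ depends only on the layers in this
interval. By \eqref{e:vol} at scale $m$, its $\PP$-probability is at most a
negligible function $\delta_m$ of $m$. Its $\QQ$-probability is at most
\[
\Lambda_n^{-2}\sum_{w_-,u,w_+,y}\tau(w_-)\,\delta_m\,\tau(y-w_+)
\le Cm^{2d+2}\delta_m,
\]
because $u$ and $w_+$ lie within distance $Cm$ of $w_-$, while $t(w_-)$ and
$t(y)-t(w_+)$ are at most $n$. Hence
$\EE_\QQ[|V_-||V_+|]\le Cm^{2+2\rho+\kappa/2}$.

A bypass as in \eqref{e:bypass} gives at least $m^2$ pairs
$(w,w')\in V_-\times V_+$ which have $t(w')-t(w)\ge m$ and are joined without
using bonds of the spine. By (D) and \eqref{e:sup}, the expected number of
such pairs is at most $Cm^{-2\rho-\kappa}\EE_\QQ[|V_-||V_+|]$. This proves
\eqref{e:bypass}.

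\smallskip\noindent{\em Pivotal bonds.} We sum \eqref{e:bypass} over powers of
$2$. There is then a constant $\ell_0$ such that, for large $n$, with
$\QQ$-probability at least $\frac12$ we have $t(y)>s$ and no bypass is longer
than $\ell_0$. Suppose that this event occurs. A non-spine bond which starts
at time $s$ and lies on an occupied path from $o$ to $y$ belongs to a bypass,
so it starts within distance $C\ell_0$ of $u$. We make vacant all non-spine
bonds that start at time $s$ within this distance. The bond of the spine
starting at $u$ is then pivotal for $o\to y$. For fixed $(u,y)$, only a fixed
set of bonds of bounded size is modified, so probabilities change by a bounded
factor. Summation over $(u,y)$, and Russo's formula, give
\begin{equation}\label{e:russo}
\frac{d}{dp}\EE|\CC_{2n}|\ge C^{-1}\Lambda_n^2\ge C^{-1}n^2.
\end{equation}

\smallskip\noindent{\em Fluctuations.} The left side of \eqref{e:russo} equals
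$\EE[|\CC_{2n}|S]/(p(1-p))$, where $S$ is the sum of
$1\{e\text{ is occupied}\}-p$ over the bonds $e$ that start in $\CC_{2n-1}$.
By exploring the cluster one bond at a time, we may regard $S$ as the sum of
the first $|\Nc||\CC_{2n-1}|$ terms of a sequence of independent, bounded and
centred random variables. By \eqref{e:vol} and Hoeffding's inequality,
$|S|\lesssim n^{(1+\rho)/2}$ w.o.p. Thus
$n^2\lesssim\Lambda_{2n}n^{(1+\rho)/2}$. Since $\eta=0$, this gives
$\rho\ge1$. The reverse inequality was proved in Section~\ref{sec-volrad}.
\end{proof}

\subsection{The exponent $\nu$}
\label{sec-nu}

\begin{lemma}\label{lem-nu}
If \eqref{e:gap} holds, then $\nu=\frac12$.
\end{lemma}

\begin{proof}
Let $m$ be large, and let $K=\lfloor m^\alpha\rfloor$ and $n=Km$, where
$0<\alpha<\nu\wedge(\kappa/10)$. Let $\QQ$ be the measure of
Section~\ref{sec-spine} with $k=1$ and $\Yc=\Z^d\times\{n\}$. Given $y$ and
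the configuration, choose an occupied path from $o$ to $y$ uniformly at
random. For $1\le i\le K$, let $X_i$ be its spatial increment over the time
interval $[(i-1)m,im-m']$, where $m'=\lfloor\sqrt m\rfloor$. We call
$[im-m',im]$ the $i$th \emph{gap}.

By Lemma~\ref{lem-rad}(b), $|X_i|\lesssim m^\nu$ w.o.p. By
Lemma~\ref{lem-eta},
\[
\QQ(X_i=x)\le\big(\max_{t\le n}\chi_t\big)^2\,\|\tau_{m-m'}\|_\infty
\lesssim m^{-d\nu}.
\]
Together, these imply that $\EE_\QQ|X_i|^2=m^{2\nu+o(1)}$. We will show that
\begin{equation}\label{e:cov}
|\EE_\QQ[X_i\cdot X_{i'}]|\lesssim m^{2\nu-\kappa/10}\qquad(i<i').
\end{equation}
The total increment over the gaps is $\lesssim Km^{\nu/2}$ w.o.p. By the
choice of $\alpha$, it then follows that $R_n^2=Km^{2\nu+o(1)}$. Since also
$R_n^2=(Km)^{2\nu+o(1)}$, this gives $\nu=\frac12$. It remains to prove
\eqref{e:cov}.

\smallskip\noindent{\em Reflection.} Let $\hat\xi_s=\{x:(x,s)\to y\}$. Call
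the time $s$ \emph{free} if there is an $x_0$ such that
\[
\xi_s\cap\hat\xi_s=\xi_s\cap(2x_0-\hat\xi_s)=\{x_0\}.
\]
In this case, let $\sigma_s$ be the map that applies $x\mapsto2x_0-x$ to $y$
and to all bonds after time $s$. It is an involution of the event that $s$ is
free, and it preserves $\QQ$. It maps the occupied paths from $o$ to $y$
bijectively onto those of the new configuration, and reverses their increments
after time $s$.

An \emph{obstruction} at time $s$ consists of a vertex $w\ne\gamma_s$ with
$t(w)=s$, and two occupied paths which use no bond of the spine. The first
leads from some $\gamma_{s-r}$ to $w$. The second leads from $w$, or from the
reflection of $w$ through $\gamma_s$, to some $\gamma_{s+r'}$. The \emph{span}
of the obstruction is $r\vee r'$. A time is free if and only if it has no
obstruction.

For any fixed path $\gamma$, it follows from \eqref{e:sup}, with $\rho=1$ and
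$\eta=0$, that the $\PP$-probability of an obstruction at $s$ with span
greater than $\ell$ is at most
\begin{equation}\label{e:obs}
4\sum_{r>\ell}\|\tau_r\|_\infty\sum_{r'\le r}\chi_{r'}\le C\ell^{-\kappa/2}.
\end{equation}
Choose $\ell_0$ so that this is at most $\frac12$ for $\ell=\ell_0$. There is
no obstruction of span at most $\ell_0$ if all non-spine bonds starting at
$\gamma_{s-\ell_0},\dots,\gamma_{s-1}$ are vacant. By the Harris--FKG
inequality, the $\PP$-probability that there is no obstruction at $s$ is
therefore at least some $c_0>0$, independent of $\gamma$ and $s$.

\smallskip\noindent{\em Choice of the time.} Let $\ell=\lfloor m^{1/4}\rfloor$
and $N=\lceil\log^2m\rceil$. Fix times $s_1<\dots<s_N$ in the $i$th gap, spaced
$2\ell$ apart. Let $A$ be the event that some $s_h$ is free, and that no $s_h$
has an obstruction of span greater than $\ell$. Obstructions of span at most
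$\ell$ at different $s_h$ use disjoint sets of layers. By (D) and
\eqref{e:obs},
\begin{equation}\label{e:Ac}
\QQ(A^c)\le CN\ell^{-\kappa/2}+(1-c_0)^N\le m^{-\kappa/10}.
\end{equation}

Let $\Omega_h$ be the event that $s_h$ is the first free time among
$s_1,\dots,s_N$, and let $\Omega_h'=\Omega_h\cap\sigma_{s_h}(\Omega_h)$. The
events $\Omega_h'$ are disjoint. Since $\Omega_h'$ is invariant under
$\sigma_{s_h}$, we have $\EE_\QQ[X_i\cdot X_{i'};\Omega'_h]=0$.

We claim that $A\cap\Omega_h\subset\Omega'_h$. On $A\cap\Omega_h$, each
$s_{h'}$ with $h'<h$ has an obstruction of span at most $\ell$, which uses
only bonds before time $s_h$. These bonds are not changed by $\sigma_{s_h}$,
and the part of $\gamma$ before time $s_h$ still extends to an occupied path
to the new endpoint. So $s_{h'}$ is not free after the reflection, which
proves the claim. Hence
\[
|\EE_\QQ[X_i\cdot X_{i'}]|\le\EE_\QQ\big[|X_i||X_{i'}|\,;A^c\big],
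\]
and \eqref{e:cov} follows from \eqref{e:Ac}.
\end{proof}

\subsection{Proof of Theorems~\ref{thm-1} and \ref{thm-2}}

If (a) of Theorem~\ref{thm-2} fails, then \eqref{e:gap} holds. By
Lemmas~\ref{lem-eta}--\ref{lem-nu}, $(\rho,\eta,\nu)=(1,0,\frac12)$, and
\eqref{e:gap} then says that $d>4$. By \eqref{e:sup}, the triangle diagram is
at most
\[
\sum_{n\ge0}\|\tau_n\|_\infty\sum_{s=0}^n\chi_s\chi_{n-s}<\infty .
\]
Thus (b) holds. The two alternatives exclude each other, since $d\nu>2$ and
$\eta+2\rho=2$ in case (b).

The lower bound on $\|\tau_n\|_\infty$ is the first inequality of
\eqref{e:sakai}. The upper bound is the second inequality of \eqref{e:sakai}
in case (a), and is Lemma~\ref{lem-eta} in case (b). This proves
Theorem~\ref{thm-2}. Since (b) cannot hold when $d\le4$, Theorem~\ref{thm-1}
follows. \qed

\subsection{Proof of Theorem~\ref{thm-3} and Corollary~\ref{cor-vol}}

Theorem~\ref{thm-3} follows from Proposition~\ref{prop-adv} and
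$\bar\theta_n\ge\theta_n$.

For the corollary, let $D=1+\eta+\rho$ and fix a small $\eps>0$. By
\eqref{e:vol}, $|\CC_{2n}|<n^{D+\eps}$ w.o.p. Up to negligible errors, we
therefore have $\PP(|\CC|\ge n^{D+\eps})\le\theta_n$, and also
\[
n^{1+\eta+o(1)}=\EE|\CC_{2n}\setminus\CC_n|
\le n^{D-\eps}\theta_n+n^{D+\eps}\,\PP(|\CC|\ge n^{D-\eps}).
\]
The first term on the right side is of smaller order than the left side, so
$\PP(|\CC|\ge n^{D-\eps})\ge n^{-\rho-2\eps}$ for large $n$. Since $\eps$ is
arbitrary, the corollary follows. \qed

\end{document}
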